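\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,hyperref}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Ex}{Example}
\newtheorem{Def}{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cyc}{cyc}
\def\PRF{\noindent{\bf Proof.} }
\def\BX{\hfill$\Box$\medskip}

\begin{document}

\centerline{\Large Manin matrices and Mirkovi\'c--Vilonen cycles}

\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\large\bf Abstract}
\vskip 0.5cm

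Let $N\subset SL_{r+1}$ be the group of upper unitriangular matrices. We prove, for every $r$, that all cluster monomials of $\CC[N]$ belong to the Mirkovi\'c--Vilonen basis. This answers, in type $A$, a question that goes back to Anderson and Kogan. We also prove that every element of the dual canonical basis is a combination of Mirkovi\'c--Vilonen basis elements with nonnegative integer coefficients.

The tool is Talalaev's determinant of a Manin matrix. We read this difference operator as a triangular matrix depending on one variable. The linear algebra of Manin matrices locates the poles of this matrix and of its inverse, and so turns the spectrum of a Heisenberg chain into an effective cycle in the affine Grassmannian. The coefficients above are the multiplicities of this cycle.

\tableofcontents

\section{Introduction and Summary of the Results}

The ring $\CC[N]$ has three much studied bases: the dual canonical basis, the dual semicanonical basis, and the Mirkovi\'c--Vilonen (MV) basis. The last one comes from the geometric Satake correspondence. Its elements $b_Z$ are indexed by certain subvarieties $Z$ of the affine Grassmannian, the MV cycles. The three bases do not coincide in general \cite{BKK,Ka}.

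The ring $\CC[N]$ is also a cluster algebra, and each of these bases is expected to contain its cluster monomials. This is a theorem for the dual semicanonical basis \cite{GLS} and for the dual canonical basis \cite{KKKO,Qin}. For the MV basis the question goes back to the work of Anderson and Kogan in type $A$ \cite{AK}; see also \cite{BKK,Ka}. The cases known to us are the flag minors and the groups $SL_2,SL_3,SL_4$ \cite{BKK} (see also \cite{BDK}), and the clusters attached to certain reduced words \cite{BGL}.

We settle the question for all $SL_{r+1}$ by means of the following class of matrices.

\begin{Def}
A matrix $M$ over an associative ring is a Manin matrix if $[M_{ij},M_{kl}]=[M_{kj},M_{il}]$ for all $i,j,k,l$.
\end{Def}

Chervov and Falqui \cite{CF} observed that a Lax matrix $T(u)$ of Yangian type becomes a Manin matrix after multiplication by the shift $\tau=e^{-\partial_u}$. Ordinary linear algebra then applies to Talalaev's quantum spectral curve \cite{Ta}
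\[
\cD={\det}^{col}\bigl(1-KT(u)\tau\bigr),\qquad K=\mathrm{diag}(z_1,\dots,z_n).
\]
Our main observation is that {\em $\cD$ defines a point of the affine Grassmannian}. The operator $\cD$ acts on functions on the set $\ZZ+t$ by a lower unitriangular matrix $g(t)$, and we take the lattice spanned by the columns of $g(t)$. We establish the following facts.
\begin{itemize}
\item Section \ref{poles}: the determinant formula confines the poles of $g(t)$ to certain rows. The MacMahon--Wronski formula confines the poles of $g(t)^{-1}$ to certain columns.
\item Section \ref{finite}: consequently the map from the joint spectrum of the coefficients of $\cD$ to the affine Grassmannian is finite. As $K$ varies, its image is an effective cycle, which we call the spectral cycle.
\item Sections \ref{generic} and \ref{collide}: for the Lax matrix of a standard module over the degenerate affine Hecke algebra, the spectral cycle is the fusion product of explicit MV cycles.
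\end{itemize}

\paragraph{Applications to the MV basis.}
Simple modules over the Hecke algebra correspond to the dual canonical basis, and their spectral cycles are effective by construction. This gives the first result (Section \ref{positivity}).

\begin{Th}\label{ThA}
Every element of the dual canonical basis of $\CC[N]$ is a linear combination of elements of the MV basis with nonnegative integer coefficients.
\end{Th}

A short argument with exchange relations then gives the main result (Section \ref{cluster}).

\begin{Th}\label{ThB}
Every cluster monomial of $\CC[N]$ belongs to the MV basis.
\end{Th}

It follows that MV basis elements have positive Laurent expansions in every cluster, and that the MV basis of $SL_5$ is the dual canonical basis. The definitions and published results that we need about these bases are collected in the Appendix, as (M1)--(M3), (D1), (D2) and (C).

\paragraph{Remarks.}
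1) The idea that the change of basis in Theorem \ref{ThA} should be a characteristic cycle map is not ours. It was proposed in terms of truncated shifted Yangians (see \cite{Ka}), and Leroux-Lapierre \cite{LL} gave evidence for it through equivariant multiplicities. We know of no earlier proof of the positivity. Our construction does not use shifted Yangians.

2) Joint spectra of Gaudin and Heisenberg models were related to Calogero--Moser spaces and to spaces of quasi-exponentials by Mukhin, Tarasov and Varchenko \cite{MTV1,MTV2}. Reading an operator as a point of an infinite Grassmannian is in the spirit of Wilson \cite{Wi}. The argument of Section \ref{cluster} resembles those used for indecomposable positive elements of cluster algebras \cite{SZ}.

3) Our results concern type $A$ only.

\section{Manin matrices and Talalaev's determinant}

\subsection{The determinant and its inverse}

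Let $A_j$ and $H_j$ be the antisymmetrizing and symmetrizing idempotents on $(\CC^n)^{\otimes j}$. For an $n\times n$ matrix $M$, let $M_a$ denote $M$ acting in the $a$-th factor. We call these factors auxiliary, and write $E_{pq}$ for matrix units.

\begin{Prop}[\cite{GLZ,CF}; see {\cite[Chapter 3]{Mo}}]\label{manin}
If $M$ is a Manin matrix, then
\begin{equation}\label{absorb}
A_jM_1\cdots M_j=A_jM_1\cdots M_jA_j,\qquad M_1\cdots M_jH_j=H_jM_1\cdots M_jH_j .
\end{equation}
Moreover, as formal series graded by the degree in the entries of $M$,
\begin{align*}
{\det}^{col}(1-M)&=\sum_{j=0}^n(-1)^j\Tr A_jM_1\cdots M_j,\\
{\det}^{col}(1-M)^{-1}&=\sum_{j\ge0}\Tr M_1\cdots M_jH_j .
\end{align*}
\end{Prop}
The last identity is the MacMahon--Wronski formula.

\subsection{Lax matrices of Yangian type}

A matrix $T(u)$ is of Yangian type if
\[
R(u-v)T_1(u)T_2(v)=T_2(v)T_1(u)R(u-v),\qquad R(u)=1-P/u,
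\]
where $P$ is the flip. If the operators $e_{pq}$ form a representation of $gl_n$, and $Q=\sum E_{pq}\otimes e_{pq}$, then $1+Q/(u-x)$ is of Yangian type. So is a product of such matrices whose entries commute with one another.

Let $\tau f(u)=f(u-1)$ and $K=\mathrm{diag}(z_1,\dots,z_n)$, where the $z_p$ are central variables. Put $T^{(j)}(u)=T_1(u)T_2(u-1)\cdots T_j(u-j+1)$, and
\[
B_j(u)=\Tr K^{\otimes j}A_jT^{(j)}(u),\qquad C_j(u)=\Tr K^{\otimes j}T^{(j)}(u)H_j .
\]

\begin{Prop}[\cite{KS,Ta,CF}]\label{tal}
If $T(u)$ is of Yangian type, then $KT(u)\tau$ is a Manin matrix, and $[B_i(u),B_j(v)]=0$ for all $i,j$.
\end{Prop}

By Proposition \ref{manin},
\begin{equation}\label{DD}
\cD=\sum_{j=0}^n(-1)^jB_j(u)\tau^j,\qquad \cD^{-1}=\sum_{j\ge0}C_j(u)\tau^j .
\end{equation}
We shall compute $T^{(j)}$ with the following identities.

\begin{Lem}\label{tele}
Let $Q_1,\dots,Q_j,A,H$ be elements of an algebra, and put
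\[
\Pi=\Bigl(1+\frac{Q_1}{u}\Bigr)\Bigl(1+\frac{Q_2}{u-1}\Bigr)\cdots\Bigl(1+\frac{Q_j}{u-j+1}\Bigr).
\]
\begin{enumerate}
\item If $AQ_aQ_b=-AQ_b$ for all $a<b$, then $A\Pi=A\bigl(1+\sum_aQ_a/u\bigr)$.
\item If $Q_aQ_bH=Q_aH$ for all $a<b$, then $\Pi H=\bigl(1+\sum_aQ_a/(u-j+1)\bigr)H$.
\end{enumerate}
\end{Lem}

\PRF Use induction on $j$. In (1), apply the induction hypothesis to the first $j-1$ factors. The coefficient of $AQ_j$ becomes $\frac1{u-j+1}\bigl(1-\frac{j-1}u\bigr)=\frac1u$. In (2), apply it to the last $j-1$ factors. The coefficient of $Q_1H$ becomes $\frac1u\bigl(1+\frac{j-1}{u-j+1}\bigr)=\frac1{u-j+1}$. \BX

\section{Lax matrices from Hecke algebra modules}

\subsection{Drinfeld's construction}

The degenerate affine Hecke algebra $\cH_n$ is generated by the symmetric group $S_n$, with simple transpositions $\sigma_i$, and by commuting elements $x_1,\dots,x_n$. The relations are
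\[
x_{i+1}=\sigma_ix_i\sigma_i+\sigma_i,\qquad \sigma_ix_j=x_j\sigma_i\quad(j\ne i,i+1).
\]
Let $U=\CC^n$, and let $\cM$ be a finite-dimensional $\cH_n$-module. Write $Q^i$ for the matrix $Q$ of the $i$-th factor of $U^{\otimes n}$. On $\cM\otimes U^{\otimes n}$ we have the Lax matrix of Yangian type
\begin{equation}\label{lax}
T(u)=\Bigl(1+\frac{Q^1}{u-x_1}\Bigr)\cdots\Bigl(1+\frac{Q^n}{u-x_n}\Bigr).
\end{equation}
If $P^{ii'}$ exchanges two factors of $U^{\otimes n}$, then
\begin{equation}\label{QQ}
Q^iQ^{i'}=Q^iP^{ii'}\qquad(i\neq i').
\end{equation}
Let $D(\cM)=(\cM\otimes U^{\otimes n})^{S_n}$. This is an exact functor of $\cM$.

\begin{Lem}[Drinfeld \cite{Dr}]
The entries of $T(u)$ preserve $D(\cM)$.
\end{Lem}

\PRF Let $P=P^{i,i+1}$ and $\hat\sigma=\sigma_i\otimes P$. All factors of (\ref{lax}) other than those numbered $i,i+1$ commute with $\hat\sigma$. The product of these two, multiplied by $(u-x_i)(u-x_{i+1})$, is
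\[
(u-x_i)(u-x_{i+1})+u(Q^i+Q^{i+1})+Y,\qquad Y=Q^iP-Q^ix_{i+1}-Q^{i+1}x_i .
\]
The first two terms commute with $\hat\sigma$, and
\[
\hat\sigma Y\hat\sigma-Y=(Q^i-Q^{i+1})(\sigma_i-P).
\]
The right side kills $\hat\sigma$-invariant vectors. Hence $Y$ preserves these vectors. \BX

\subsection{Standard modules}

A segment is a set of integers $\Delta=[a,b]$ with $1\le a\le b\le r$. Let $\mm=(\Delta_1,\dots,\Delta_k)$, where $\Delta_l=[a_l,b_l]$ has $n_l$ elements, and let $n=\sum n_l$. Consider the subalgebra $\cH_\mm\subset\cH_n$ generated by the $x_i$ and by $S_{n_1}\times\dots\times S_{n_k}$. It has a one-dimensional module on which permutations act trivially and
\[
(x_1,\dots,x_n)=(a_1,a_1+1,\dots,b_1,\ \dots,\ a_k,a_k+1,\dots,b_k).
\]
The standard module is $I(\mm)=\mathrm{Hom}_{\cH_\mm}(\cH_n,\CC)$.

For $s=(s_1,\dots,s_k)\in\CC^k$, consider the space $W(\mm,s)=\bigotimes_l\Sym^{n_l}U$ with the Lax matrix
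\begin{equation}\label{laxW}
T(u)=\Bigl(1+\frac{Q^{[1]}}{u-b_1-s_1}\Bigr)\cdots\Bigl(1+\frac{Q^{[k]}}{u-b_k-s_k}\Bigr),
\end{equation}
where $Q^{[l]}$ is the matrix $Q$ of the $l$-th symmetric power.

\begin{Lem}\label{std}
Let the $x_i$ be the numbers listed above, with $s_l$ added to those of the $l$-th segment. Then (\ref{laxW}) is the restriction of (\ref{lax}) to $W(\mm,s)\subset U^{\otimes n}$. Moreover $D(I(\mm))\cong W(\mm,0)$, compatibly with the Lax matrices.
\end{Lem}

\PRF By (\ref{QQ}), Lemma \ref{tele}(2) applies to the factors of each segment, with $H$ the symmetrizer of these factors. This proves the first claim. Evaluation at $1$ is an $\cH_\mm$-linear map $I(\mm)\to\CC$, so it intertwines the matrices (\ref{lax}). As an $S_n$-module, $I(\mm)$ is coinduced from the trivial module of $S_{n_1}\times\dots\times S_{n_k}$. By Frobenius reciprocity, evaluation maps $D(I(\mm))$ bijectively onto $W(\mm,0)$. \BX

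The $B_j(u)$ commute with the diagonal subalgebra of $gl_n$. We restrict them to the subspace $V\subset W(\mm,s)$ of weight $(1,\dots,1)$. It does not depend on $s$, and
\begin{equation}\label{dimV}
\dim V=\frac{n!}{n_1!\cdots n_k!}.
\end{equation}

\subsection{The poles of the determinant and of its inverse}\label{poles}

Let $\epsilon_j(z)$ be the elementary symmetric polynomials, and put
\[
\pi(u)=\prod_l(u-b_l-s_l),\qquad \chi(u)=\prod_l\prod_{c\in\Delta_l}(u-c-s_l).
\]

\begin{Prop}\label{pole}
As operators on $V\otimes\CC[s,z]$:
\begin{enumerate}
\item $\pi(u)B_j(u)$ is a polynomial in $u$;
\item $\chi(u-j+1)\,C_j(u)$ is a polynomial in $u$;
\item $B_j(u)=\epsilon_j(z)\bigl(1+j/u\bigr)+O(u^{-2})$ as $u\to\infty$.
\end{enumerate}
\end{Prop}

\PRF Suppose $T=T'T''$, where the entries of $T'$ commute with those of $T''$. Then $T^{(j)}=T'^{(j)}T''^{(j)}$. Applying (\ref{absorb}) to the Manin matrices $T'\tau$ and $T''\tau$, we see that $A_jT^{(j)}$ and $T^{(j)}H_j$ are multiplicative in $T$. So it is enough to compute them for one factor.

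On a symmetric power we have $e_{pq}=y_p\partial_{y_q}$. Hence $e_{pq}e_{p'q'}=y_py_{p'}\partial_{y_q}\partial_{y_{q'}}+\delta_{qp'}e_{pq'}$. For two auxiliary spaces $a<b$ this gives
\[
Q_aQ_b=G+P_{ab}Q_b=G+Q_aP_{ab},\qquad P_{ab}G=G,
\]
where $G$ collects the second order terms. Thus $A_jQ_aQ_b=-A_jQ_b$. By Lemma \ref{tele}(1) and (\ref{laxW}),
\begin{equation}\label{Bj}
B_j(u)=\Tr K^{\otimes j}A_j\prod_{l=1}^k\Bigl(1+\frac{Q^{[l]}_1+\dots+Q^{[l]}_j}{u-b_l-s_l}\Bigr),
\end{equation}
which proves (1).

On $U$ itself $G=0$, so $Q_aQ_bH_j=Q_aH_j$. By Lemma \ref{tele}(2), the $i$-th factor of (\ref{lax}) contributes only the denominator $u-x_i-j+1$ to $C_j(u)$. Restriction to $W(\mm,s)$ proves (2).

The terms of order $1$ and $u^{-1}$ in (\ref{Bj}) are
\[
\sum_{|J|=j}\ \prod_{p\in J}z_p\,\Bigl(1+u^{-1}\sum_{p\in J}e_{pp}\Bigr),
\]
where $J\subset\{1,\dots,n\}$ and $e_{pp}$ acts on the whole tensor product. On $V$ we have $e_{pp}=1$, which proves (3). \BX

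\section{The quantum spectral curve and the affine Grassmannian}

Fix $\mm$. Let $\Omega\subset\CC^k$ be the open set where no difference $s_l-s_{l'}$ is a nonzero integer of absolute value at most $n+r$. It contains $0$. Put $\cO=\CC[\Omega]$.

Let $\cA\subset\mathrm{End}(V)\otimes\cO[z]$ be the $\cO$-algebra generated by the $z_p$ and by the coefficients of the polynomials $\pi(u)B_j(u)$. It is commutative by Proposition \ref{tal}, and it is finite over $\cO[z]$. We grade it by the degree in $z$, so that $B_j$ has degree $j$.

A point of $\Spec\cA$ consists of values of $s$ and $z$ and of a joint eigenvalue of the $B_j(u)$. Proposition \ref{pole} holds at every such point. For part (2), note that (\ref{DD}) expresses $C_j$ through shifts of the $B_i$. The polynomial in (2) is therefore the quotient of an element of $\cA[u]$ by a monic polynomial in $\cO[u]$, so it lies in $\cA[u]$.

\subsection{The determinant as a triangular matrix}

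\begin{Def}
Let $g(t)$ be the lower unitriangular matrix with entries
\[
g_{ab}(t)=(-1)^{a-b}B_{a-b}(a+t),\qquad -n\le b\le a\le r,
\]
where $B_j=0$ for $j>n$. Let $g^0(t)$ be its principal block with indices $0,\dots,r$.
\end{Def}

By (\ref{DD}), the inverse matrix has entries $C_{a-b}(a+t)$. So row $a$ of $g$ has denominator $\pi(a+t)$, and column $b$ of $g^{-1}$ has denominator $\chi(b+1+t)$. In view of the definition of $\Omega$, the following holds at any point of $\Spec\cA$.
\begin{itemize}
\item[(R)] Row $a$ of $g$ is regular at $t=s_l$, unless $a=b_{l'}$ for some $l'$ with $s_{l'}=s_l$.
\item[(K)] Column $b$ of $g^{-1}$ is regular at $t=s_l$, unless $b+1\in\Delta_{l'}$ for some $l'$ with $s_{l'}=s_l$.
\end{itemize}
Together these two statements confine the singularity to a diagonal block.

\begin{Lem}\label{window}
Let $g$ be a lower unitriangular matrix over $\CC(t)$, and let $J$ be an interval of indices. Suppose that the rows of $g$ outside $J$, and the columns of $g^{-1}$ to the left of $J$, are regular at $t_0$. Let $g_J$ be the principal block of $g$ on $J$, extended by the identity. Then $g_J^{-1}g$ is regular at $t_0$.
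\end{Lem}

\PRF Split the indices into those before $J$, in $J$, and after $J$. Write the first two block rows of $g$ as $(\alpha,0,0)$ and $(\beta,\gamma,0)$. Multiplication by $g_J^{-1}$ changes only the second block row, which becomes $(\gamma^{-1}\beta,1,0)$. The $(2,1)$ block of $g^{-1}$ is $-\gamma^{-1}\beta\alpha^{-1}$, and it is regular. Since $\alpha$ is regular, so is $\gamma^{-1}\beta$. \BX

\subsection{The spectral cycle}\label{finite}

Put $f(t)=\prod_l(t-s_l)$, and let $\hat\cA$ be the $f$-adic completion of $\cA[t]$. For $0<|m|\le n+r$ the polynomial $t-s_l+m$ is invertible in $\hat\cA$, because its resultant with $f$ is a unit of $\cO$. Hence the entries of $g^0$ lie in $f^{-1}\hat\cA$. Every element of $f^{-1}\hat\cA$ is uniquely the sum of an element of $\hat\cA$ and of a polar part $p(t)/f(t)$, with $p\in\cA[t]$ of degree less than $k$. Solving one diagonal after another, we get a unique factorization into lower unitriangular matrices
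\begin{equation}\label{fact}
g^0=h\,g_+ ,
\end{equation}
where $g_+$ has entries in $\hat\cA$ and the entries of $h-1$ are polar parts. Explicitly, $h_{ab}$ is the polar part of $g_{ab}-\sum_{b<c<a}h_{ac}(g_+)_{cb}$. Its coefficients are homogeneous of degree $a-b$.

Let $\mathbb A$ be the affine space whose coordinates are these coefficients, graded accordingly. We have obtained a morphism
\[
\Phi:\Spec\cA\longrightarrow\mathbb A\times\Omega .
\]
The fibre $\mathbb A\times\{s\}$ is a subvariety of the cell $\cU_s$ of the Beilinson--Drinfeld Grassmannian (see Section \ref{appMV}).

\begin{Prop}\label{fin}
The morphism $\Phi$ is finite.
\end{Prop}

\PRF Consider a point of $\Spec\cA$ at which $h=1$. Then $g^0$ is regular at each $s_l$. By (R) and (K), Lemma \ref{window} applies with $J=[0,r]$, so $g$ is regular at each $s_l$. Row $b_l$ of $g$ contains $\pm B_j(b_l+t)$ for all $j\le n$. Hence no $B_j(u)$ has a pole at $u=b_l+s_l$. By Proposition \ref{pole}(1) and (3), each $B_j(u)$ is constant, and $j\,\epsilon_j(z)=0$. Therefore $z=0$ and $B_j=0$ for $j\ge1$.

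So the generators of $\cA$, all of which have positive degree, are nilpotent modulo the coefficients of $h-1$. The quotient of $\cA$ by these coefficients is thus a finite $\cO$-module. The graded Nakayama lemma finishes the proof. \BX

It follows that $V\otimes\cO[z]$ is a coherent sheaf on $\mathbb A\times\Omega$. It is flat over $\Omega$. Its fibre over $s$ is $V\otimes\CC[z]$, whose support has dimension $n$.

\begin{Def}
The spectral cycle is $\Sigma(\mm,s)=\frac1{n!}\sum_Y\mu_Y[Y]$. Here $Y\subset\cU_s$ runs over the $n$-dimensional components of the support of $V\otimes\CC[z]$, and $\mu_Y$ is the length of this module at the generic point of $Y$.
\end{Def}

Now let $L$ be a composition factor of $I(\mm)$. Then $D(L)$ is a subquotient of $W(\mm,0)$. Its weight $(1,\dots,1)$ subspace, tensored with $\CC[z]$, is a subquotient of $V\otimes\CC[z]$, and the same recipe gives a cycle $\Sigma(L)$ in $\cU_0$. This cycle is {\em effective}. It depends only on $L$, because (\ref{fact}) at $s=0$ depends only on the operators $B_j(u)$ on $D(L)$. Since $D$ is exact and lengths are additive,
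\begin{equation}\label{add}
\Sigma(\mm,0)=\sum_L[I(\mm):L]\;\Sigma(L).
\end{equation}

\subsection{Distinct points}\label{generic}

For a segment $\Delta=[a,b]$, consider the affine space
\begin{equation}\label{root}
Z^\circ_\Delta=\Bigl\{\,1+t^{-1}\sum_{c=a-1}^{b-1}\gamma_cE_{bc}\ :\ \gamma_c\in\CC\Bigr\}\subset\cU_0 .
\end{equation}

\begin{Prop}\label{gen}
If $s\in\Omega$ has distinct coordinates, then under the identification $\cU_s=\cU_0\times\dots\times\cU_0$ we have
\[
\Sigma(\mm,s)=[Z^\circ_{\Delta_1}\times\dots\times Z^\circ_{\Delta_k}].
\]
\end{Prop}

\PRF Take a point of $\Spec\cA$ over $s$, and work near $t=s_l$. Only row $b_l$ of $g^0$ can have a pole there, and the pole is simple. By (K), the columns of $(g^0)^{-1}$ with index less than $a_l-1$ are regular. By Lemma \ref{window}, $g^0$ has the same class at $s_l$ as its block on $J=[a_l-1,b_l]$. This block is
\[
\begin{pmatrix}\alpha&0\\ \rho&1\end{pmatrix}=\begin{pmatrix}1&0\\ \rho\alpha^{-1}&1\end{pmatrix}\begin{pmatrix}\alpha&0\\0&1\end{pmatrix},
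\]
where $\alpha$ is regular and unitriangular, and the row $\rho$ has at most a simple pole. So the class lies in $Z^\circ_{\Delta_l}$.

Thus $V\otimes\CC[z]$ is supported on $Y=\prod_lZ^\circ_{\Delta_l}$, which is an affine space of dimension $n$. We find $\mu_Y$ from Hilbert series. The coordinate $\gamma_c$ in (\ref{root}) has degree $b-c$, so the Hilbert series of $Y$ is $\prod_l\prod_{i=1}^{n_l}(1-q^i)^{-1}$. That of $V\otimes\CC[z]$ is $\dim V\,(1-q)^{-n}$. Comparing the poles of order $n$ at $q=1$ gives $\dim V=\mu_Y/\prod_ln_l!$. By (\ref{dimV}), $\mu_Y=n!$. \BX

\subsection{Colliding points}\label{collide}

Let $X_{ab}$, $0\le a<b\le r$, be the matrix entries on $N$. Put $X_{[a,b]}=X_{a-1,b}$ and $X_\mm=\prod_lX_{\Delta_l}$. For $F=\sum m_Zb_Z\in\CC[N]$, write $\cyc(F)=\sum m_Z[Z^\circ]$, where $Z^\circ$ is the part of the MV cycle $Z$ lying in $\cU_0$.

\begin{Prop}\label{fus}
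$\Sigma(\mm,0)=\cyc(X_\mm)$.
\end{Prop}

\PRF For a coherent sheaf which is flat over a smooth curve, the cycle of a fibre is the limit of the cycles of the nearby fibres \cite[\S10.1]{Fu}. So $\Sigma(\mm,s)$ commutes with limits along lines in $\Omega$.

We use induction on $k$. For $k=1$ the claim is Proposition \ref{gen} together with (M3). Let $k>1$ and $\mm'=(\Delta_1,\dots,\Delta_{k-1})$. Fix a small $\varepsilon\ne0$. For $s'\in\CC^{k-1}$ near $0$ we have $\cU_{(s',\varepsilon)}=\cU_{s'}\times\cU_0$, algebraically in $s'$. If $s'$ has distinct coordinates, Proposition \ref{gen} gives
\[
\Sigma(\mm,(s',\varepsilon))=\Sigma(\mm',s')\times[Z^\circ_{\Delta_k}].
\]
Let $s'\to0$ along a general line. By the induction hypothesis,
\[
\Sigma(\mm,(0,\varepsilon))=\cyc(X_{\mm'})\times[Z^\circ_{\Delta_k}].
\]
Now let $\varepsilon\to0$. By (M1) and (M3), the limit of the right side is $\cyc(X_{\mm'}X_{\Delta_k})$. \BX

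\begin{Ex}\rm
Let $r=n=2$ and $\mm=([1,1],[2,2])$. The module $I(\mm)$ has two composition factors, which $D$ sends to $\Sym^2U$ and $\Lambda^2U$. On both of them $B_2=\epsilon_2\,u/(u-2)$. The remaining data are
\begin{align*}
\Sym^2U:&\quad B_1=\epsilon_1\frac{u-1}{u-2},&h&=1+t^{-1}(2\epsilon_2E_{20}-\epsilon_1E_{21}),\\
\Lambda^2U:&\quad B_1=\epsilon_1\frac{u}{u-1},&h&=1+t^{-1}(2\epsilon_2E_{20}-\epsilon_1E_{10}).
\end{align*}
In each case the $z$-plane covers an MV cycle $2!$ times. The two cycles give the two terms of $X_{01}X_{12}=X_{02}+(X_{01}X_{12}-X_{02})$.
\end{Ex}

\section{Applications to the Mirkovi\'c--Vilonen basis}

\subsection{Application to the dual canonical basis}\label{positivity}

Let $b_L$ be the element of the dual canonical basis attached by (D1) to a simple module $L$.

\begin{Prop}\label{main}
$\cyc(b_L)=\Sigma(L)$.
\end{Prop}

\PRF By (D1), $X_\mm=\sum_L[I(\mm):L]\,b_L$. Comparing with (\ref{add}) and Proposition \ref{fus}, we get
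\[
\sum_L[I(\mm):L]\,\bigl(\cyc(b_L)-\Sigma(L)\bigr)=0\qquad\text{for every }\mm .
\]
In each weight, the matrix of the multiplicities $[I(\mm):L]$ is invertible by (D1). \BX

\noindent{\bf Proof of Theorem \ref{ThA}.} The coefficients of $b_L$ in the MV basis are nonnegative, because $\Sigma(L)$ is effective. They are integers, because $b_L$ is an integer combination of the $X_\mm$, and each $\cyc(X_\mm)$ is integral by (M1) and (M3). \BX

\subsection{Application to cluster monomials}\label{cluster}

By (D2) and Theorem \ref{ThA}, a cluster monomial $F$ has an expansion
\begin{equation}\label{exp}
F=\sum_Zm_Zb_Z,\qquad m_Z\ge0 .
\end{equation}
We shall show that every $b_Z$ with $m_Z>0$ is proportional to $F$. This suffices, by the next lemma.

\begin{Lem}\label{scalar}
If an element $F$ of the dual canonical basis is proportional to $b_Z$, then $F=b_Z$.
\end{Lem}

\PRF Suppose $F$ is not constant. Choose $i$ with $\partial_iF\ne0$, and apply to $F$ and $b_Z$ the largest divided power of $\partial_i$ that does not kill them. By (M2) and (D2), we obtain elements of the same two bases, with the same ratio and of smaller weight. In weight zero both bases consist of the function $1$. \BX

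\begin{Lem}\label{init}
The monomials in the initial cluster belong to the MV basis.
\end{Lem}

\PRF Consider the product $\xi(w)=R_1R_2\cdots R_r\in N$, where
\[
R_p=\xi_r(w_{p,r})\,\xi_{r-1}(w_{p,r-1})\cdots\xi_p(w_{p,p})=1+\sum_{c\ge p}w_{p,c}E_{c-1,c}.
\]
It corresponds to a reduced word for the longest permutation, so $w\mapsto\xi(w)$ has dense image. The Taylor coefficients of $b_Z(\xi(w))$ are positive multiples of values at $1$ of iterated derivatives $\partial_{i_1}\cdots\partial_{i_m}b_Z$. By (M2), $b_Z(\xi(w))$ is a nonzero polynomial with nonnegative coefficients.

The minor of $\xi(w)$ with rows $0,\dots,q$ and columns $c,\dots,c+q$ is a sum over families of nonintersecting paths. At step $p$ a path either stays, or moves from $j-1$ to $j$ with $j\ge p$. The path starting at $0$ can never move again once it has stayed. So it moves exactly at the steps $1,\dots,c$. This forces all the other paths to move at these steps, after which they have arrived. There is only one family, and the minor is a monomial in $w$.

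Hence, if $F$ is a monomial in the initial cluster, then $F(\xi(w))$ is a monomial in $w$. No cancellation can occur in (\ref{exp}), so each $b_Z$ occurring there is proportional to $F$. \BX

\begin{Lem}\label{mut}
Suppose that all monomials in a cluster belong to the MV basis. Then the same holds for every cluster obtained from it by one mutation.
\end{Lem}

\PRF Write the exchange relation as $yy'=p_++p_-$. Here $y$ is the old variable, $y'$ is the new one, and $p_\pm$ are distinct monomials in the variables common to the two clusters. A monomial in the new cluster has the form $F=p\,y'^m$, where $p$ is a monomial in the common variables. Multiplying (\ref{exp}) by $y^m$ gives
\[
\sum_Zm_Z\,y^mb_Z=\sum_{i=0}^m\binom mi\,p\,p_+^ip_-^{m-i}.
\]
By hypothesis, $y^m$ and the monomials on the right belong to the MV basis. By (M1), each $y^mb_Z$ is a nonnegative combination of basis elements, so there is no cancellation on the left. Therefore, if $m_Z>0$,
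\[
y^mb_Z=p\,p_-^m\,\varphi(v),\qquad v=p_+/p_-,
\]
for a polynomial $\varphi$ of degree at most $m$. Equivalently,
\[
b_Z=p\,y'^m\,\frac{\varphi(v)}{(1+v)^m}.
\]
By (C), $b_Z$ is a Laurent polynomial in the new cluster. Since $v$ is a nonconstant Laurent monomial in that cluster, $(1+v)^m$ divides $\varphi(v)$. The degree bound shows that the quotient is constant. So $b_Z$ is proportional to $F$. \BX

\noindent{\bf Proof of Theorem \ref{ThB}.} Every cluster is reached from the initial one by finitely many mutations. Apply Lemmas \ref{init} and \ref{mut}. \BX

\begin{Cor}
The Laurent expansion of any $b_Z$ in any cluster has nonnegative integer coefficients.
\end{Cor}

\PRF Multiply $b_Z$ by a monomial of the cluster that clears its denominator. The product is a combination of monomials of the cluster, which are MV basis elements by Theorem \ref{ThB}. Its coefficients are therefore structure constants of the MV basis, and (M1) applies. \BX

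\begin{Cor}
For $SL_5$ the MV basis is the dual canonical basis.
\end{Cor}

\PRF In this case the cluster algebra has finite type, and the cluster monomials form a basis of $\CC[N]$ (see \cite{GLS}). They lie in both bases. \BX

\section{Concluding remarks and open problems}

We have not treated the types $D$ and $E$. The proof of Lemma \ref{mut} does not use the type. So the analogue of Theorem \ref{ThB} would follow from the analogue of Theorem \ref{ThA}, together with one cluster whose monomials lie in the MV basis. What is special to type $A$ is the reading of a difference operator as a unitriangular matrix.

Proposition \ref{main} identifies the coefficients in Theorem \ref{ThA} as multiplicities, but gives no combinatorial rule for them. Nor have we addressed the explicit determinantal formulas conjectured in \cite{AK}.

The Calogero--Moser cellular characters of the groups $G(\ell,1,n)$ are also defined by multiplicities in joint spectra, and they are conjecturally related to canonical bases (see \cite{JL}). It would be interesting to decide whether they are computed by the cycles $\Sigma(L)$, and hence by the MV basis.

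\section{Appendix}

Rows and columns of matrices in $SL_{r+1}$ are numbered $0,\dots,r$. For $1\le i\le r$ put $\xi_i(w)=1+wE_{i-1,i}$, and
\[
(\partial_iF)(\xi)=\frac{d}{dw}F(\xi_i(w)\xi)\Big|_{w=0},\qquad F\in\CC[N].
\]

\subsection{The Mirkovi\'c--Vilonen basis}\label{appMV}

Let $N^-$ be the group of lower unitriangular matrices. In the affine Grassmannian $SL_{r+1}(\CC((t)))/SL_{r+1}(\CC[[t]])$, consider the orbits $S_+^\nu=N((t))\,t^\nu$ and $S_-^0=N^-((t))\cdot1$. Let $\nu$ be a sum of $n$ simple roots. The MV cycles of weight $\nu$ are the irreducible components $Z$ of the closure of $S_+^\nu\cap S_-^0$. They have dimension $n$. (The stable MV cycles of \cite{BKK} are their translates by $t^{-\nu}$.) We put $Z^\circ=Z\cap S_-^0$, which is open and dense in $Z$.

For $s\in\CC^k$, let $\cU_s$ be the set of $h\in N^-(\CC(t))$ that have poles only at $s_1,\dots,s_k$ and satisfy $h(\infty)=1$. Then $\cU_0=S_-^0$, and the $\cU_s$ form the $N^-$-orbit of the base point in the Beilinson--Drinfeld Grassmannian. For $s',s''$ with no common coordinate, taking the local classes of $h$ gives $\cU_{(s',s'')}=\cU_{s'}\times\cU_{s''}$. A factor supported at one point $s_l$ is identified with $\cU_0$ by the coordinate $t-s_l$.

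Baumann, Kamnitzer and Knutson \cite{BKK} construct a basis $\{b_Z\}$ of $\CC[N]$, with $b_Z$ homogeneous of the weight of $Z$. It has the following properties (see also \cite{AK,BGL}).
\begin{itemize}
\item[(M1)] $b_{Z'}b_{Z''}=\sum_Zm_Zb_Z$, where $\sum_Zm_Z[Z^\circ]$ is the limit as $\varepsilon\to0$ of the cycle $[Z'^\circ\times Z''^\circ]$ in $\cU_{(0,\varepsilon)}$. In particular, the structure constants are nonnegative integers.
\item[(M2)] The basis contains $1$. Each $\partial_ib_Z$ is a nonnegative combination of basis elements. The last nonzero divided power $\partial_i^mb_Z/m!$ is a basis element.
\item[(M3)] The closure of the space (\ref{root}) is an MV cycle, and its basis element is the flag minor $X_\Delta=X_{a-1,b}$.
\end{itemize}
In (M3) we have fixed one of two conventions. They differ by the anti-automorphism of $N$ that fixes every $\xi_i(w)$. This anti-automorphism preserves the dual canonical basis and the set of cluster monomials, so the choice does not affect our theorems.

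\subsection{The dual canonical basis and clusters}

\begin{itemize}
\item[(D1)] Consider the finite-dimensional $\cH_n$-modules, $n\ge0$, on which all eigenvalues of the $x_i$ lie in $\{1,\dots,r\}$. The sum of their Grothendieck groups is isomorphic to $\ZZ[X_{ab}]$, with $[I(\mm)]\mapsto X_\mm$. The simple modules go to the dual canonical basis. This is the theorem of Ginzburg, Lusztig and Ariki; see \cite{Ar,LNT}, and \cite{Lu} for the passage to the degenerate algebra. Induced and coinduced modules have the same composition factors.
\item[(D2)] The dual canonical basis contains all cluster monomials \cite{KKKO,Qin}. The last nonzero divided power $\partial_i^mb/m!$ of one of its elements $b$ again belongs to it (Kashiwara, Lusztig; see \cite{BKK}).
\item[(C)] $\CC[N]$ is a cluster algebra \cite{BFZ,GLS}. An initial cluster consists of the minors with rows $0,\dots,q$ and columns $c,\dots,c+q$, for $q\ge0$, $c\ge1$ and $c+q\le r$. Every element of $\CC[N]$ is a Laurent polynomial in every cluster. Here clusters include the frozen variables, and cluster monomials have nonnegative exponents.
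\end{itemize}

\end{document}
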